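\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\Bin}{\mathsf B}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}

\title{Dynamic Dictionary with Optimal Time\\ down to Logarithmic Redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dynamic dictionary that stores $n$ keys from a polynomial universe with $R\le n$ redundant bits needs $\Omega(\log^* n+\log(n/R))$ time per operation. Li, Liang, Yu and Zhou matched this bound for $R\ge n/\polylog n$.

We match it for every $R$ down to a constant number of words, and keep the expected query time constant. The data structure reads $n^\eps$ bits of lookup tables and random seeds that do not depend on the data. Thus $O(\log n)$ expected update time is possible with $n^\eps$ redundant bits in total, or with $O(\log n)$ redundant bits if the tables and seeds are shared. The main ingredient is an adapter that is organized as a routing network instead of a tree, and whose routing state takes no extra space.
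\end{abstract}

\section{Introduction}

A dictionary stores up to $n$ pairs, each made of a distinct key in $[U]=\{0,\dots,U-1\}$ and a value in $[V]$. Pairs can be inserted and deleted, and a query returns the value of a key or reports that the key is absent. A dictionary has \emph{redundancy} $R$ if it occupies $\mathcal B(U,V,n)+R$ bits, where
\[
 \mathcal B(U,V,n)=\log\binom Un+n\log V .
\]
We consider the standard regime $U=n^{1+\Theta(1)}$ and $1\le V\le n^{O(1)}$.

Bender et al.~\cite{BFK} obtained redundancy $O(n\log^{(k)}n)$ with $O(k)$ time. Li, Liang, Yu and Zhou~\cite{LB} proved this optimal, and showed that redundancy $R\le n$ requires time $\Omega(\log^*n+\log(n/R))$ in the cell-probe model with $\Theta(\log n)$-bit words, already for $V=1$. The same authors~\cite{LLYZ} then gave a matching upper bound, with constant expected query time, for $R\ge n/\polylog n$.

For smaller $R$, the best bounds we know of come from the ordered dictionaries of Kuszmaul, Liang and Zhou~\cite{KLZ}, who reach redundancy $n/2^{(\log n)^{1/3-o(1)}}$ with $O(\log n/\log\log n)$ amortized time. Their compressed treap stores $K$ keys with $O(1)$ redundant words, $O(\log^3K)$ update time and $O(\log^2K)$ query time, using a table of size $\mathrm{poly}(K,\log U)$. Hashing into such treaps gives update time $O(\log^3(n/R))$ when $n^{1-\delta}\le R\le n/\log n$, for a small constant $\delta$. Even for static dictionaries, the smallest redundancy known with constant query time on the word RAM is $n^\eps$, most of which is tables and seeds~\cite{Yu,HLYZZ}. Recent work~\cite{DA,Dom} studies the different regime of small sets in large universes.

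We show that the lower bound of~\cite{LB} is tight down to a constant number of redundant words.

\begin{theorem}\label{thm:main}
Let $U=n^{1+\Theta(1)}$ and $V\le n^{O(1)}$, and fix $\eps>0$. There is a constant $c$ such that for every $R\in[c\log n,\,n]$ there is a dictionary with redundancy $R$, expected update time $O(\log^*n+\log(n/R))$ and expected query time $O(1)$, on a word RAM with word size $\Omega(\log n)$. It reads $O(n^\eps)$ bits of lookup tables and random seeds that are independent of the data.

In particular, for $R\ge n^{\Omega(1)}$ the same bounds hold when the tables and seeds are counted in the redundancy.
\end{theorem}

Answers are always correct. The time bounds hold for each operation of any sequence that is chosen independently of the random bits. Space is measured between operations. An operation uses $\polylog n$ words of scratch space, except in the unlikely event that it uses the fail mode of Section~\ref{sec:whole}. The lower bound of~\cite{LB} is proved against a fixed input distribution, so free tables and seeds do not affect it. We do not address $R=o(\log n)$.

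A dictionary is \emph{strongly history-independent} if its memory is determined by its current contents and its random bits. Such dictionaries need time $\Omega(\log\frac{n\log U}{R})$~\cite{LB}, which was known to be tight for $R\ge n/\polylog n$~\cite{Kus,LLYZ}. Our construction extends this range as well.

\begin{theorem}\label{thm:hi}
In the setting of Theorem~\ref{thm:main}, for every $R\in[c\log n,\,n]$ there is a strongly history-independent dictionary with redundancy $R$, expected update time $O(\log\frac{n\log U}{R})$ and expected query time $O(1)$.
\end{theorem}

\subsection{Organization}
Section~\ref{sec:overview} explains the ideas, and Section~\ref{sec:tools} fixes the parameters and coding tools. Section~\ref{sec:net} constructs the network adapter, from which Section~\ref{sec:dict} builds the dictionary. The appendices treat the hash functions and the binomial estimates.

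\section{Overview}\label{sec:overview}

After an initial hashing step, it suffices to store $N=\mathrm{poly}(n/R,\log n)$ keys with $O(1)$ redundant words and $O(\log N)$ update time. We hash these keys into buckets of polylogarithmic size. The length of a bucket's encoding depends on its number of keys, and the main task is to store these variable-length encodings together.

The \emph{adapters} of~\cite{DS,LLYZ} concatenate a few variable-length arrays with no redundancy. Resizing an array moves a number of words that is logarithmic in the array lengths. In a tree of adapters the lengths, and even their fluctuations, grow exponentially with the height, so the total cost is nearly quadratic in $\log N$.

\subsection{Replacing the Tree by a Network}
We arrange the buckets in a network whose width halves at each stage. Every vertex keeps a fixed number of words. It cuts the remaining words, its \emph{load}, into blocks of $s=\polylog n$ words and sends each block to one of two successors at random. This averages out the fluctuations, so all loads stay polylogarithmic. An update changes the loads along one path. We use one adapter-like matching for every $\Theta(\log\log n)$ stages, and each of them moves $O(\log\log n)$ words. This gives $O(\log N)$ moves in total.

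\subsection{Knowing the Loads without Storing Them}
The loads are determined by the bucket sizes and the random choices, so storing them would waste $N/\polylog n$ bits. Recomputing one from scratch would take polynomial time. We get around this in three steps.

First, we lay out the memory so that most operations need only the loads modulo $s$. Exact loads are needed with probability about $1/s$, so we may spend polylogarithmic time to find them.

Second, the ``random'' choices are a small part of the data itself, masked by hash functions. We call this part \emph{cold}, since operations rarely touch it. The choices can then be stored in trees that give their partial sums, at no cost in space.

Third, exact loads also require partial sums of the carries that arise when incomplete blocks are merged. A carry depends on the residues both entering and leaving a vertex, so the carries of different stages are correlated, and separate trees for the stages would waste space. We use cold data to split each bucket size into two pieces, $k_v=\alpha_v+\beta_v$. The piece $\alpha_v$ cancels the incoming residues, and $\beta_v$ has the outgoing residue. The two pieces behave like independent binomial variables, so the network decomposes into constant-size \emph{gadgets} that can be coded independently. Each gadget has a three-number summary that rarely changes, and the partial sums of these summaries supply the carries.

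\paragraph{Sources of the techniques.}
The matching scheme comes from~\cite{BKPTW,LLYZ}, and the fail mode follows~\cite{LLYZ}. Our sum trees are the spillover trees of P\v{a}tra\c{s}cu~\cite{Pat}, and we change bases as Dodis, P\v{a}tra\c{s}cu and Thorup~\cite{DPT} do. Making random choices with data is bits-back coding~\cite{HC}, and storing information in the order of keys is standard in implicit data structures~\cite{Mun}. Yu~\cite{Yu} paired a fast common case with a slow succinct structure. Our network is wired like a wavelet matrix~\cite{CNO}. Lemma~\ref{lem:bin}(b) is a binomial form of lattice smoothing~\cite{MR}. The constant-time decoding of summaries borrows the sandwiching idea of Propp and Wilson~\cite{PW}.

\section{Hashing and Coding Tools}\label{sec:tools}

Until Section~\ref{sec:whole}, we store $N$ or $N-1$ keys from $[U]$. Here $\log^{c_3}n\le N\le 2n$, $UV\le n^{O(1)}$, and $p:=N/U\le n^{-\gamma}$ for a constant $\gamma>0$.

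\paragraph{Parameters.}
Let $\tau$ be a power of two within a factor $2$ of $\log^{c_1}n$, and set
\[
 s=\tau^{c_2},\qquad \sigma=s\tau,\qquad \Lambda=\tau^2 .
\]
We write $\tO(f)$ for $f\log^{O(1)}n$. The exponents in $\tO(\cdot)$ and in $\tau^{O(1)}$ are always \emph{absolute} constants, while the exponent in ``$\polylog n$'' is unrestricted. We choose $c_1$ so that every term $\tO(1/\tau)$ below is $o(1)$, then the integer $c_2$ so that every term $\tau^{O(1)}/s$ is $o(1)$, and then $c_3\ge6$ so that $N\ge\sigma^3$. Let $\lambda=\floor{(\log\log n)/10}$. A table indexed by $O(8^\lambda)$ numbers of $O(\log\log n)$ bits has $n^{o(1)}$ entries.

Our encodings are defined only when certain quantities are \emph{typical}. This will hold \emph{with high probability}, meaning with probability $1-O(N^{-C})$ for an arbitrarily large constant $C$. Until Section~\ref{sec:whole}, time bounds count only the work done before an atypical value is met. The constant $\kappa$ in the definitions of typicality is large in terms of $C$ and the other constants above. The power of two $A=n^{O(1)}$ is chosen last and is sufficiently large.

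\paragraph{Known tools.} We use the following results.
\begin{itemize}[nosep]
\item An array of $\ell\le n^{O(1)}$ cells over $[Q]$, where $Q\le n^{O(1)}$, can be stored in $\ceil{\ell\log Q}$ bits with constant-time reads and writes, given $O(\log n)$ precomputed words~\cite{DPT}. All our arrays are stored this way. There are $O(\log n)$ of them.
\item Predecessor search among $\polylog n$ fixed $O(\log n)$-bit integers takes constant time~\cite{FW}.
\item There are constant-time hash functions on $O(\log n)$-bit strings, stored in $n^{\eps/2}$ bits, that are $n^{\Omega(1)}$-wise independent unless an event of probability $n^{-C}$ occurs~\cite[Theorem~1 and Lemma~2]{Tho}. Each use below has its own independent function.
\item There is a random family of injections from sets $X$ of balls to sets $Y$ of bins, $|X|\le|Y|$, such that inserting or deleting one ball or bin relocates $O(\log|X|)$ balls in expectation~\cite[Lemma~3.2]{LLYZ}. The injection is computed in polynomial time from uniformly random orders of all balls and bins, so by symmetry the bin of each ball is uniform in $Y$. We call this the \emph{matching scheme}.
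\end{itemize}
Sums of $n^{\Omega(1)}$-wise independent variables have the same moments of order up to $\log^2n$ as fully independent sums. We therefore use the usual tail bounds for deviations of up to $\log n$ standard deviations; see~\cite{SSS}.

\subsection{Buckets, Leaves and IDs}
A \emph{class} at depth $d$ is a residue class of $[U]$ modulo $2^d$. The classes form a binary tree. A class $I$ has size $U_I\in\{\floor{U/2^d},\ceil{U/2^d}\}$, which determines the sizes of its descendants, and it has \emph{mean} $\mu_I=N/2^d$. We name the classes at three depths.
\begin{itemize}[nosep]
\item The $m$ \emph{buckets} have mean $b\in[\sigma^2,2\sigma^2)$. We number them from left to right, so a dyadic interval of buckets is a class.
\item The \emph{leaves} have mean $\mu\in[\kappa_0\log N,2\kappa_0\log N)$, for a large constant $\kappa_0$.
\item Each leaf consists of $g=\Theta(\mu)$ classes called \emph{IDs}. The index of a key within its ID is its \emph{quotient}.
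\end{itemize}

\begin{lemma}\label{lem:hash}
There is a random permutation of $[U]$, stored in $O(n^{\eps/2})$ bits and computable and invertible in constant time, with the following properties. Apply it to a fixed set of $N$ or $N-1$ keys, and let $k_I$ be the number of keys that land in class $I$.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item If $\mu_I\ge\mu$ and $1\le z\le\min(\sqrt{\mu_I},\log n)$, then $\Pr[|k_I-\mu_I|>z\sqrt{\mu_I}]=O(e^{-\Omega(z^2)}+n^{-C})$.
\item With high probability, every leaf has at least $\mu/2$ IDs with exactly one key, and the product of $k_I!$ over its IDs is $2^{O(\mu)}$.
\item Fix $x\in[U]$. There is a random bucket $v^*$, equal to the bucket of $x$ with probability $1-n^{-\Omega(1)}$, such that \textup{(a)} holds conditioned on $v^*$. Given that the bucket of $x$ receives a particular set of at most $2b$ keys, the IDs of these keys and of $x$ are, up to statistical distance $n^{-\Omega(1)}$, independent and uniform in the bucket.
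\end{enumerate}
\end{lemma}
The proof is in Appendix~\ref{app:hash}. From now on we identify keys with their images.

\subsection{Headers and Sum Trees}\label{sec:sumtree}
Suppose we must store an \emph{outcome} $i$ and a number $x\in[W_i]$, and may pass a \emph{spill} in $[K]$ to someone else. Choose disjoint sets $\mathcal H_i\subseteq[M]$ with $|\mathcal H_i|\ge\ceil{W_i/K}$. The spill is $x\bmod K$. The \emph{header} is the element of $\mathcal H_i$ with index $(\floor{x/K}+\xi)\bmod|\mathcal H_i|$, where $\xi$ is a random seed from a range much larger than $M$. The spill does not depend on $\xi$, and the header is almost uniform in $\mathcal H_i$.

If $2^t$ divides $M$, the \emph{prefix} of a header $h$ is $\floor{2^th/M}$. We may store the prefix apart from the rest of the header. A prefix is \emph{reserved} for $i$ if all headers with that prefix lie in $\mathcal H_i$. Each of our sets $\mathcal H_i$ consists of a possibly empty run of reserved prefixes and one further interval.

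A \emph{sum tree} is a complete binary tree in which each node $u$ has a label $\Phi_u\in\mathbb Z^d$, $d\le3$, and the label of an inner node is the sum of the labels of its children $u_0,u_1$. Each node has a weight function $P_u\ge0$ of total mass $1\pm n^{-\omega(1)}$, and a box of typical labels on which $P_u\ge n^{-O(1)}$. We require $P_u=P_{u_0}*P_{u_1}\pm n^{-\omega(1)}$ pointwise.

\begin{lemma}[cf.~\cite{Pat}]\label{lem:tree}
Suppose all labels are typical and each bottom node $u$ holds a spill in $[\ceil{AP_u(\Phi_u)}]$. Then the labels and spills can be represented by the root's label, a root spill of the same form, and one header over $[M]$ per inner node, where $M=(1+O(n^{-2}))A$. One more such header stores the root's label and spill. Decoding or changing a bottom node involves only the headers of its ancestors.
\end{lemma}
\begin{proof}
At an inner node $u$, the outcome is $i=\Phi_{u_0}$, the number $x$ is the pair of the children's spills, and $K=\ceil{AP_u(\Phi_u)}$. Put
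\[
 q_i=P_{u_0}(i)\,P_{u_1}(\Phi_u-i)/P_u(\Phi_u).
\]
The outcomes that make both children typical form a box. On it, $q_i\ge n^{-O(1)}$, $\sum_iq_i\le1+n^{-\omega(1)}$, and $\ceil{W_i/K}\le(1+n^{-4})Aq_i$. So sets of size $(1+n^{-3})Aq_i\pm O(1)$ suffice. When no prefixes are reserved, we take consecutive intervals in lexicographic order, and their endpoints may be computed with additive error $O(1)$. The last header uses the root's label as the outcome, with $K=1$.
\end{proof}

\subsection{Binomial Weights}
For an integer or half-integer $y\ge n^{\Omega(1)}$, let $\Bin_y(j)=\binom yjp^j(1-p)^{y-j}$ for $0\le j\le y$, and let $\Bin_y(j)=0$ otherwise. Appendix~\ref{app:bin} proves the next two lemmas.

\begin{lemma}\label{lem:bin}
Let $y,y'\le U$ satisfy $py,py'\ge\sigma^2/4$.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item If $|j-py|\le\sqrt{py}\log^2n$, then $\Bin_y(j)$ is $1\pm\tO(1/\sigma)$ times the density at $j$ of the Gaussian with mean and variance $py$.
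\item For all integers $k$ and $r$, $\sum_{j\equiv r\ (\mathrm{mod}\ s)}\Bin_y(j)\Bin_{y'}(k-j)=\Bin_{y+y'}(k)/s\pm n^{-\omega(1)}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:num}
Let $d\le3$ and $\log^2n\le\Sigma\le n^{O(1)}$. Let $f_1,f_2$ be distributions on $\mathbb Z^d$, each with mass $n^{-\omega(1)}$ outside a known cube of side $\Sigma\log n$. Suppose their Fourier transforms on $[-\pi,\pi]^d$ have modulus at most $e^{-\Omega(\Sigma^2\|\theta\|^2)}+n^{-\omega(1)}$, and can be evaluated to $O(\log n)$ bits in $\tO(1)$ time. Then, for any box $Y$ and positive integer $a$, both $f_1(x)$ and $\sum_{i\in Y}f_1(ai)f_2(x-ai)$ can be computed to any inverse polynomial additive error in $\tO(1)$ time.
\end{lemma}

\section{Network Adapters}\label{sec:net}

In this section the bucket counts $k_v$ are those produced by Lemma~\ref{lem:hash}, and each operation concerns the bucket of some fixed key. The operations and the stored contents must not depend on the adapter's own random bits. A \emph{word} has $\ceil{\log n}$ bits.

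\begin{theorem}[Network adapter]\label{thm:net}
Let $Q_1,Q_2\le n^{O(1)}$, and let $\ell_0$, $\ell_1+b$ and $\ell_2-b$ all be $\Theta(b)$. Suppose each bucket $v$ owns a spill in $[\ceil{A\Bin_{U_v}(k_v)}]$, an array of $\ell_0$ words, a stack of $\ell_1+k_v$ cells over $[Q_1]$, and a stack of $\ell_2-k_v$ cells over $[Q_2]$. With high probability, all of these and the counts can be stored in
\[
 m\log A+m\ell_0\ceil{\log n}+(m\ell_1+N)\log Q_1+(m\ell_2-N)\log Q_2+O(\log n)
\]
bits. Reading a count, or reading or writing a spill, word or cell, takes $O(1)$ expected time. For words and cells this holds even conditioned on the counts. Changing a count by one, which resizes both stacks and resets the spill, takes $O(\log N)$ expected time.
\end{theorem}

A count is typical if $|k_v-b|\le\sqrt{\kappa b\log n}$. The construction uses $O(\Lambda)$ \emph{cold bits} per bucket. Each is a bit from the buckets' word arrays, XORed with a hash bit. The encoding will determine these bits, so they are removed from the arrays. Section~\ref{sec:cold} selects them and pays for accessing them. We use separate hash functions for each stage of the network and each kind of use. Hence the cold bits of one stage and kind are uniform and $n^{\Omega(1)}$-wise independent, conditioned on the data and all the others.

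\subsection{The Routing Network}
For $0\le t\le H:=\log m-2$, put $m_t=m/2^{t+1}$. \emph{Stage} $t$ consists of the \emph{vertices} $(t,x)$ for $x\in[m_t]$, and vertex $(t,x)$ is bucket $m_t+x$. Buckets $0$ and $1$ are not vertices; we store their counts and spills explicitly. For $t<H$ and $a\in\{0,1\}$, the \emph{$a$-successor} of $u=(t,x)$ is
\[
 u^a=(t+1,\ \floor{x/4}+a\,m_t/4).
\]
Thus every vertex outside stage $0$ has four predecessors.

A vertex $u$ before stage $H$ has $\Lambda$ cold bits $e_{u,0},\dots,e_{u,\Lambda-1}$, its \emph{directions}. Its \emph{load} consists of units numbered $0,\dots,T_u-1$, and unit $i$ goes to the successor named by $e_{u,\floor{i/s}}$. For $v=(t,x)$ the load is
\begin{equation}\label{eq:load}
 T_v=k_v-o_v+(\text{number of units sent to }v),\qquad o_v=\bar o_t+(-1)^x\rho_t(\floor{x/2}).
\end{equation}
Here $\rho_t$ is a hash function into $[s]$. The integers $\bar o_t$ are chosen in order so that $D_t:=b-\bar o_t+2D_{t-1}$, with $D_{-1}=0$, is within $1$ of $s\Lambda/2$.

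Write $T_v=sZ_v+r_v$ with $r_v\in[s]$. Call $e_v:=e_{v,Z_v}$ the \emph{active direction} of $v$. The load is typical if $\Lambda/4\le Z_v\le3\Lambda/4$.

\begin{lemma}\label{lem:load}
With high probability, $T_v=s\Lambda/2\pm\tO(\sigma)$ for all $v$. In particular, all loads are typical.
\end{lemma}
\begin{proof}
Let $v$ be in stage $t$, and assume the earlier stages are typical. A vertex $u$ sends $T_u/2+\zeta_u$ units to $u^0$ and $T_u/2-\zeta_u$ units to $u^1$, where $\zeta_u$ is a sum of at most $\Lambda$ terms of size at most $s$ with random signs. Let $w(u)$ be the probability that a uniform random walk from $u$ visits $v$. Unrolling~\eqref{eq:load} gives
\[
 T_v-D_t=\sum_uw(u)(k_u-b)+\sum_u\bigl(w(u^0)-w(u^1)\bigr)\zeta_u\pm s ,
\]
because the $\rho$-terms of earlier stages cancel in adjacent pairs.

Consider stage $t-j$. If $2^j\le m_t$, then $w=2^{-j}$ on a dyadic interval of $4^j$ vertices and $w=0$ elsewhere. By Lemma~\ref{lem:hash}(a), this stage contributes $2^{-j}\tO(\sqrt{4^jb})=\tO(\sigma)$ to the first sum. By the randomness of its directions, it contributes $2^{-j}\tO(s\sqrt{4^j\Lambda})=\tO(\sigma)$ to the second.

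If $2^j>m_t$, then $w=1/m_t$ on this whole stage and on the next, so the stage contributes nothing to the second sum. The buckets in none of these stages form the class $[0,2m_t^2)$. Since $\sum_u(k_u-b)\in\{-1,0\}$ over all buckets, these stages together contribute $\tO(\sqrt{2m_t^2b})/m_t=\tO(\sigma)$ to the first sum. Finally, $s\Lambda=\sigma\tau$.
\end{proof}

Changing $k_v$ by one changes the loads by one along a single path from $v$ to stage $H$, the \emph{update path}. Given $v$, this path is a uniform random walk independent of the counts. Given the counts and all earlier stages, each $r_u$ is uniform, because of $\rho_t$.

\subsection{Storing the Counts}\label{sec:counts}
We encode the counts, the spills and the cold bits in four steps.

\paragraph{Step 1: Split the counts.}
Let $v$ be a vertex and $y=U_v/2$. We choose \emph{pieces} $\alpha_v$ and $\beta_v$ with
\begin{equation}\label{eq:split}
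 \alpha_v+\beta_v=k_v,\qquad \alpha_v\equiv o_v-\sum_{u:\ u^{e_u}=v}r_u\pmod s .
\end{equation}
By~\eqref{eq:load}, this implies $\beta_v\equiv r_v \pmod s$.

Among the solutions with $\Bin_y(\alpha)\Bin_y(\beta)\ge A^{-1/2}$, let $\pi(\alpha)$ be the distribution proportional to this product. These solutions have both pieces in the \emph{window} $b/2\pm\sigma\log n$. By Lemma~\ref{lem:bin}(b),
\[
 \pi(\alpha)=(1\pm n^{-4})\,s\,\Bin_y(\alpha)\Bin_y(\beta)/\Bin_{U_v}(k_v).
\]
Divide $[A/s]$, in order of $\alpha$, into intervals of length $\pi(\alpha)A/s\pm1$. A cold number $z_v\in[A/s]$ selects an interval, and hence $\alpha_v$.

A piece with value $j$ carries a spill in $[\ceil{(1+n^{-2})A\Bin_y(j)}]$. By the formula for $\pi$, the two spills of the pieces can hold the bucket's spill together with the position of $z_v$ in its interval. With tables, this step and its inverse take constant time.

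\begin{claim}\label{clm:split}
Over the choice of $z_v$, the following hold.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item $\alpha_v-k_v/2$ has mean $O(n^{-2})$ in absolute value and is subgaussian with parameter $O(\sigma)$.
\item If $k_v$ changes by one and the residue in~\eqref{eq:split} does not, then $\alpha_v$ is unchanged with probability $1-\tO(1/s)$. If the residue changes by $\pm1$ and $k_v$ does not, then $\alpha_v$ changes by the same $\pm1$ with probability $1-\tO(1/s)$.
\end{enumerate}
\end{claim}
\begin{proof}
For the mean in (a), apply Lemma~\ref{lem:bin}(b) using $j\Bin_y(j)=py\Bin_{y-1}(j-1)$. The tail bound follows from Lemma~\ref{lem:bin}(a).

In both cases of (b), Lemma~\ref{lem:bin}(a) shows that corresponding values of $\pi$ differ by a factor $1\pm\tO(1/\sigma)$, apart from outcomes of total mass $O(n^{-3})$. So each of the $\tO(\tau)$ interval endpoints moves by a $\tO(1/\sigma)$ fraction of the range. The claim follows since $\tau/\sigma=1/s$.
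\end{proof}

\paragraph{Step 2: Form gadgets.}
A \emph{gadget} has as \emph{inputs} four vertices with the same successors, and as \emph{outputs} those successors $v_0,v_1$. Its \emph{state} consists of $\eta=(e_u,r_u)_{u\text{ input}}$, the four pieces $\beta_u$, the two pieces $\alpha_{v_a}$, and the spills of these six pieces. Define
\[
 \omega(\eta)=\Bigl(\sum_ur_u,\ \ o_{v_0}-\sum_{u:\,e_u=0}r_u,\ \ o_{v_1}-\sum_{u:\,e_u=1}r_u\Bigr).
\]
The gadget's \emph{summary} is the integer vector
\[
 \phi=(\phi_*,\phi_0,\phi_1)=\frac1s\Bigl[\Bigl(\sum_u\beta_u,\ \alpha_{v_0},\ \alpha_{v_1}\Bigr)-\omega(\eta)\Bigr].
\]
Substituting into~\eqref{eq:load}, we obtain for $v=v_a$
\begin{equation}\label{eq:blocks}
 Z_v=\sum_{u\text{ input}}\#\{j<Z_u:e_{u,j}=a\}+\phi_a+\floor{\beta_v/s}.
\end{equation}

At the start of the network, $(0,x)$ and $(0,x+m_0/2)$ are the outputs of a gadget with no inputs. It is treated like the others, without $\eta$ and $\phi_*$. At the end, the two pieces $\beta_v$ of stage $H$ and their spills are stored explicitly.

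The gadgets with outputs in one stage are, in order, the bottom nodes of a sum tree whose labels are sums of summaries. A node $u$ of height $h$ covers $2^h$ gadgets. Their inputs form a class $I_*$, and their two kinds of outputs form classes $I_0$ and $I_1$. Let $G$ have three independent coordinates, with weights $\Bin_{U_I/2}$ for $I=I_*,I_0,I_1$. Let $\Gamma$ be the sum of $\omega(\eta)$ over the $2^h$ gadgets, for uniform vectors $\eta$ independent of each other and of $G$. We set
\[
 P_u(\Phi)=s^3\Pr[G-\Gamma=s\Phi].
\]
(For gadgets without inputs the factor is $s^2$.) These weights only define the code; the actual summaries need not follow them. Conditioning on the two children's vectors $\Gamma$ and applying Lemma~\ref{lem:bin}(b) in each coordinate gives $P_u=P_{u_0}*P_{u_1}\pm n^{-\omega(1)}$. Summing that lemma over $k$ shows that the total mass is $1\pm n^{-\omega(1)}$.

The mean of $(G-\Gamma)/s$ is $2^h\bar\phi\pm O(1)$, where $\bar\phi$ depends only on the stage. Call $\Phi$ typical if $\|\Phi-2^h\bar\phi\|_\infty\le\tau\sqrt{\kappa2^h\log n}$. The vector $\Gamma$ is within $s2^{h/2}\log n$ of its mean except with probability $n^{-\omega(1)}$, and this distance is $\tO(1/\tau)$ standard deviations of $G$. So Lemma~\ref{lem:bin}(a) gives, for typical $\Phi$,
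\begin{equation}\label{eq:gauss}
 P_u(\Phi)=(1\pm\tO(1/\tau))\,\mathcal N_h(\Phi-2^h\bar\phi),
\end{equation}
where $\mathcal N_h$ is the centered Gaussian density with independent coordinates of variances $2^hs^{-2}(2b,\frac b2,\frac b2)$. In particular, $P_u\ge n^{-O(1)}$ on typical labels.

\begin{claim}\label{clm:tail}
For a node $u$ of height $h$ and $1\le z\le\log n$, the probability that the counts and loads are typical and $\|\Phi_u-2^h\bar\phi\|_\infty>z\tau2^{h/2}$ is $O(e^{-\Omega(z^2)}+n^{-C})$. The same holds if $u$ is the height-$h$ ancestor of a gadget that contains a given step of the update path from $v^*$.
\end{claim}
\begin{proof}
Up to $O(s)$, each coordinate of $s(\Phi_u-2^h\bar\phi)$ is a combination, with bounded coefficients, of sums of four kinds over dyadic intervals of $O(2^h)$ vertices:
\[
 \sum(k_v-b),\qquad\sum(\alpha_v-k_v/2),\qquad\sum\bigl(r_v-\tfrac{s-1}2\bigr),\qquad\sum r_v\bigl(e_v-\tfrac12\bigr).
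\]
The last two range over inputs. Each sum has Gaussian tails at scale $O(\sigma2^{h/2})$. For the first, use Lemma~\ref{lem:hash}(a). For the second, use the numbers $z_v$ and Claim~\ref{clm:split}(a). For the third, condition on earlier stages and use $\rho_t$, separately on even and odd positions. For the fourth, condition on the loads of the stage and use its directions.

In the second assertion, $u$ is determined by $v^*$ and the stages before its input stage. Given $v^*$, it is independent of the counts and of the numbers $z_v$. So the same argument applies, with Lemma~\ref{lem:hash}(c).
\end{proof}
Thus all labels are typical with high probability.

\paragraph{Step 3: Store the gadgets.}
The spills of a gadget change often, while its summary changes rarely. We must keep the frequent changes out of the sum tree.

Let $K(\phi,\eta)$ count the states with given $\phi$ and $\eta$, with $\beta_u\equiv r_u$ for each input and all pieces in the window. Let $K(\phi)=\sum_\eta K(\phi,\eta)$, and let $P$ and $G$ belong to the gadget's bottom node. For typical $\phi$, three applications of Lemma~\ref{lem:bin}(b) give
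\begin{align*}
 K(\phi,\eta)&=(1+O(n^{-2}))\,A^6s^{-3}\Pr[G=s\phi+\omega(\eta)],\\
 K(\phi)&=(1+O(n^{-2}))\,(2A)^4(A/s)^2P(\phi).
\end{align*}
By Lemma~\ref{lem:bin}(a), each of the $(2s)^4$ vectors $\eta$ accounts for a $(1\pm\tO(1/\tau))(2s)^{-4}$ fraction of $K(\phi)$.

Let $M'\in[n^3A^6,2n^3A^6)$ be a power of two. Take a cold number $y\in[M']$, and put $D=\floor{M'/K(\phi)}$. The \emph{gadget header}, over $[M']$, stores the state given $\phi$ together with $y\bmod D$. Its outcome is $\eta$, and it has no spill. Using prefixes of $O(\log\log n)$ bits, we reserve for each $\eta$ a set of prefixes that does not depend on $\phi$ and covers a $1-\tO(1/\tau)$ fraction of $\mathcal H_\eta$. Consequently,
\begin{equation}\label{eq:eta}
 \text{the prefix alone reveals $\eta$, with probability $1-\tO(1/\tau)$ over $\xi$.}
\end{equation}

The quotient $\floor{y/D}$ lies in $[\ceil{A'P(\phi)}]$ for a fixed $A'=(1+O(n^{-2}))(2A)^4(A/s)^2$. It is the gadget's spill in the sum tree, which we store by Lemma~\ref{lem:tree} with $A'$ in place of $A$. For gadgets without inputs, the factor $(2A)^4$ is absent. A change of state that preserves $\phi$ now rewrites only the gadget header. Given $\phi$, tables encode and decode this header in constant time.

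The sets $\mathcal H_i$ of the sum tree are tabulated up to height $h^*=5\log\tau$. Above that height we compute their endpoints by Lemma~\ref{lem:num} with $\Sigma=\sigma2^{h/2}$, and decode by binary search. The lemma applies because the transform of $G-\Gamma$ is a product of binomial transforms and powers of geometric sums. So any gadget can be decoded from the root in $\tO(1)$ time.

\paragraph{Step 4: Store the directions.}
The active direction $e_v$ is stored in a gadget. Consider the string of the other $\Lambda-1$ directions of $v$, and let $j_v$ be the number of ones among the first $Z_v$. Given $Z_v$ and $j_v$, this string has a rank less than $\binom{Z_v}{j_v}2^{\Lambda-1-Z_v}$. We store the low $\Lambda-1-\log A$ bits of the rank verbatim. The rest is a spill in $[\ceil{A\binom{Z_v}{j_v}2^{-Z_v}}]$.

Each stage before $H$ keeps these spills in a \emph{direction tree}, a sum tree with bottom labels $j_v$. The node for an interval $I$ uses the distribution $\mathrm{Binomial}(Z_I,\frac12)$, where $Z_I=\sum_{v\in I}Z_v$. Its typical labels are those within $\sqrt{\kappa Z_I\log n}$ of $Z_I/2$, and all labels are typical with high probability. Lemma~\ref{lem:num} computes the interval endpoints. The numbers $Z_I$ are not stored.

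\begin{lemma}\label{lem:slow}
The load and the cold bits of any vertex or gadget can be recovered in $\tau^{O(1)}$ time. After any change, the encoding can be repaired in $\tau^{O(1)}$ time per affected vertex.
\end{lemma}
\begin{proof}
We show by induction on the stage how to compute $Z_I$ and $\sum_{u\in I}j_u$ for all dyadic intervals $I$ that contain a given vertex $v$, and for their siblings. First do this for one predecessor of $v$. Then sum~\eqref{eq:blocks} over $I$, treating the two halves of the stage separately when $I$ is the whole stage.

The predecessors of $I$ form one of the intervals just handled, which gives the first term. The second term is a coordinate of a label in the sum tree below the stage. The third is a coordinate of a label in the sum tree above the stage, or is read directly if $|I|<4$. Knowing the $Z_I$, we decode the direction tree down to $v$. Since there is only one recursive call, all this takes $\tO(1)$ time. Unranking the directions takes $\Lambda^{O(1)}$ time, and the other cold numbers are obtained by inverting Steps 3 and 1.

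To repair the encoding, first decode the old values on the paths to all affected vertices and gadgets. Then re-encode these paths from the bottom up. At every other node, the label, weight function and spill are unchanged.
\end{proof}

\subsection{Reading and Changing a Count}

\begin{lemma}\label{lem:fast}
A gadget that contains the bucket being operated on, or a given step of its update path, can be decoded in $O(1)$ expected time.
\end{lemma}
\begin{proof}
It suffices to find $\phi$ in constant time with probability $1-\tO(1/\tau)$, and never to report a wrong value. In the remaining cases we decode from the root. By Lemma~\ref{lem:hash}(c), we may assume the path starts at $v^*$.

For each $h\le h^*$, let $\chi_h\in\{0,1\}$ be a random seed. At a node $u$ of height $h$, define $\delta_u$ by the coordinatewise equations
\begin{equation}\label{eq:delta}
 \Phi_{u_0}=\floor{(\Phi_u+\chi_h)/2}+\delta_u,\qquad \Phi_{u_1}=\floor{(\Phi_u+1-\chi_h)/2}-\delta_u .
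\end{equation}
Call $\delta$ \emph{small} if $\|\delta\|_\infty\le\tau\sqrt{\kappa2^h\log\tau}$. If $\Phi_u$ is typical and $\delta$ is small, then both children are typical. By~\eqref{eq:gauss}, this outcome has
\[
 q_i=(1\pm\tO(1/\tau))\,\mathcal N_{h-2}(\delta)\ge1/\polylog n,
\]
whatever the value of $\Phi_u$. So, with prefixes of $O(\log\log n)$ bits, we can reserve for each small $\delta$ a set of prefixes that does not depend on $\Phi_u$ and covers a $1-\tO(1/\tau)$ fraction of its headers. By Claim~\ref{clm:tail} and the randomness of $\xi$, the prefixes reveal $\delta_u$ at all ancestors up to height $h^*$, with probability $1-\tO(1/\tau)$.

Start at height $h^*$ with the box of all typical labels, and apply~\eqref{eq:delta} to its two extreme corners on the way down. By monotonicity, the box always contains the true label. Each step halves every side length in expectation over $\chi_h$. At the bottom, the expected side length is
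\[
 2^{-h^*}\cdot\tO(\tau2^{h^*/2})=\tO(\tau^{-3/2}).
\]
Side lengths are integers, so with probability $1-\tO(1/\tau)$ the box is the single point $\phi$. If the tree has height less than $h^*$, we start instead from the root's label, which a table decodes in constant time.

To do this in constant time, cut the bottom $h^*$ levels into $O(1)$ layers of height at most $\lambda$. Store the prefixes of each subtree of a layer contiguously. One lookup per layer extracts the prefixes on the path. They total $O((\log\log n)^2)$ bits, so one more lookup performs the whole descent.
\end{proof}

To read $k_v$, or to read or write its spill, we decode the two gadgets that contain $v$ and use Step 1. This takes $O(1)$ expected time.

\begin{lemma}\label{lem:change}
When a count changes by one, the encoding of Section~\ref{sec:counts} can be updated in $O(\log N)$ expected time.
\end{lemma}
\begin{proof}
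Walk along the update path, decoding gadgets by Lemma~\ref{lem:fast} and redoing Step 1 at each vertex. With probability $1-\tO(1/s)$, no residue $r_u$ on the path wraps around, and every $\alpha_u$ behaves as in Claim~\ref{clm:split}(b). In that case the path follows the active directions, and each $\beta_u$ changes together with $r_u$. No summary and no $Z_u$ changes, so we rewrite only $O(\log N)$ gadget headers. Otherwise we use Lemma~\ref{lem:slow}, which contributes $\tau^{O(1)}/s=o(1)$ to the expectation.
\end{proof}

\subsection{Storing the Stacks}\label{sec:stacks}
We describe the stacks over $[Q_1]$. The stacks over $[Q_2]$ use a second copy of this layout, with every height $h$ below replaced by $s\Lambda-1-h$.

\paragraph{Switches and wires.}
Consider the stages $t=0,\lambda,2\lambda,\dots$ with $m_t\ge4^\lambda$. A \emph{switch} is a dyadic interval of $4^\lambda$ vertices in such a stage, together with everything reachable from it in the next $\lambda$ stages. It ends in $2^\lambda$ vertices. The remaining stages and buckets $0,1$ form one last switch, the \emph{sink}. There are two kinds of \emph{wires}, each with a \emph{height}.
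\begin{itemize}[nosep]
\item A vertex $v$ that ends one switch and begins another is a wire from the first to the second, of height $T_v$.
\item Each bucket $v$ has a wire to the first switch that contains it. Its height is $k_v-o_v$ in stage $0$, and $k_v-o_v+s\Lambda$ in later stages. For buckets $0,1$ it is $k_v-\bar o_0$.
\end{itemize}
All heights lie in $[s,s\Lambda-s)$. By~\eqref{eq:load}, the total height entering a switch minus the total height leaving it is a constant. At the sink this difference takes two consecutive values, according to whether there are $N-1$ or $N$ keys.

The heights modulo $s$ at a switch are determined by the pairs $(e_v,r_v)$ of its vertices, together with the explicitly stored values in the case of the sink. We arrange the prefixes of the gadget headers so that those needed by one switch lie in $O(1)$ short contiguous strings. For gadgets whose inputs are interior to a switch, group them by switch. At a boundary stage, the last vertices of a switch differ only in the top $\lambda$ bits of $x$, and the first vertices of a switch differ only in the bottom $2\lambda$ bits. There we group by the remaining bits, which gives groups of at most $8^\lambda$ vertices. By~\eqref{eq:eta}, with decoding from the root as the fallback, all residues of a switch are obtained in $O(1)$ expected time over $\xi$.

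\paragraph{Placing cells.}
A wire of height $sZ+r$, where $r\in[s]$, has $s+r$ \emph{positions}. A bucket places the top $s+r$ cells of its stack in the positions of its wire. It keeps the other cells, in order, in its own array, which has the length that $Z=\Lambda$ would need. This leaves $\Lambda-Z$ unused blocks of $s$ cells, which we call \emph{holes}. The array lengths of two paired buckets have a fixed sum, so addresses take constant time to compute.

A switch uses the matching scheme, with independent randomness at each level of switches. The balls are the positions of its incoming wires. The bins are the positions of its outgoing wires and a prefix of its own array, just long enough to make the matching a bijection. The sink has one extra cell, which is a bin exactly when its height difference takes the larger value. The length of the prefix is therefore constant modulo $s$. We give the array this many cells modulo $s$, plus $10\cdot4^\lambda\Lambda$ blocks. Its unused part then consists of whole blocks, which are also holes.

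At most half of the bins of a switch are on outgoing wires. Hence a given position is traced to a physical cell through $O(1)$ switches in expectation. The matchings, and the differences between any two of them, are tabulated by residue vector. So accessing a position takes $O(1)$ expected time.

\paragraph{Filling the holes.}
A wire of height $sZ+r$ also carries $\Lambda-Z$ \emph{virtual holes}. For a bucket's wire, these are the bucket's holes. Each switch has a second matching. Its bins are its own holes and the virtual holes of its incoming wires. Its balls are the virtual holes of its outgoing wires and as many \emph{cold blocks} as make it a bijection.

The number of cold blocks of a switch is fixed. Indeed, up to additive constants, the used prefix has length $\sum_{\rm in}r-\sum_{\rm out}r=-s(\sum_{\rm in}Z-\sum_{\rm out}Z)$. So the number of own holes is a constant plus $\sum_{\rm in}Z-\sum_{\rm out}Z$, which cancels the variation in the virtual holes. The number of cold blocks is nonnegative and $O(4^\lambda\Lambda)$.

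In total we obtain a fixed array of $O(ms\Lambda)$ cold cells that fills all holes exactly. A cold cell is located in $\tau^{O(1)}$ time, by computing the exact heights with Lemma~\ref{lem:slow} and evaluating one matching per level.

\begin{lemma}\label{lem:move}
Suppose a change of a count or of a direction changes the wire heights by a total of at most $\Delta$. The layout can be updated with $O(\Delta\log\log n)$ additional expected time.
\end{lemma}
\begin{proof}
The change $\Delta_e$ on a wire $e$ is determined by the counts and the earlier stages. Given these, the height of $e$ is uniform modulo $s$. So its number $Z$ changes by $|\Delta_e|/s$ in expectation, and its residue changes by at most $2|\Delta_e|$ in expectation. To include buckets $0$ and $1$ in this statement, add $\rho_0(0)$ to their two heights throughout.

At each switch, pass from the old to the new instance of each matching by inserting bins, deleting balls, inserting balls and deleting bins, one at a time. In expectation, this relocates $O(\Delta\log\log n)$ balls in the first matchings and $O(\Delta\log\log n/s)$ balls in the second. The former cost $O(1)$ expected time each, and the latter cost $O(s)+\tau^{O(1)}=O(s)$ each. A second matching is recomputed, in $\tau^{O(1)}$ time, only if some $Z$ at its switch changes. A bucket whose $Z$ changes also moves its top $O(s)$ cells.

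To carry out the moves, first read the contents of all relocated balls under the old layout. Then write them under the new layout. Handle the first matchings from the sink back to the buckets, and the second matchings in the opposite order. After a switch is handled, each of its surviving balls has its old content, by induction along this order.
\end{proof}

\subsection{Cold Data and Redundancy Analysis}\label{sec:cold}
\begin{proof}[Proof of Theorem~\ref{thm:net}]
The bottom $\Theta(b)$ cells of every stack always lie in the bucket's own array and never move. Concatenate these parts and rotate the result by a random offset. Remove its first $O(ms\Lambda)$ cells, and store them as the cold cells. A given access meets a cold cell with probability $O(s\Lambda/b)=O(1/s)$, and then takes $\tau^{O(1)}$ time.

In the same way, concatenate and rotate the word arrays, and use their first $O(m\Lambda)$ bits as the cold bits. A given word contains a cold bit with probability $O(\Lambda/b)=O(1/s^2)$. Reading it takes $\tau^{O(1)}$ time. Writing it changes $O(\log n)$ cold bits, one at a time. Flipping a direction reroutes at most $s$ units, so it changes the loads of each later stage by a total of at most $2s$. Other cold bits affect $O(1)$ gadgets and no loads. By Lemmas~\ref{lem:slow} and~\ref{lem:move}, the write takes $s\tau^{O(1)}$ expected time. Thus every access takes $O(1)$ expected time.

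Changing a count changes the heights by a total of $O(1+H/\lambda)$. By Lemmas~\ref{lem:change} and~\ref{lem:move}, it takes $O(\log N)$ expected time.

It remains to count the space. Apart from the sinks' extra cells, every physical cell of Section~\ref{sec:stacks} holds exactly one stack cell. In Section~\ref{sec:counts}, we lose $O(n^{-2})$ bits per header and $O(\log n)$ bits to explicit values and rounding. The rest is as follows.
\begin{itemize}[nosep]
\item A gadget header is as long as the cold number $y$ that it replaces.
\item Step 4 uses $\Lambda-1$ bits per vertex and replaces $\Lambda-1$ cold bits.
\item The summary trees use $\log A'$ bits per gadget, that is, $\log(2A)$ per input and $\log(A/s)$ per output. Each vertex is an output once and an input at most once. It replaces $\log(A/s)$ cold bits for $z_v$ and, as an input, one for $e_v$.
\end{itemize}
The net cost is at most $\log A$ per vertex, as claimed.
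\end{proof}

\section{Dictionary via Network Adapters}\label{sec:dict}

We now encode each bucket in the form that Theorem~\ref{thm:net} requires. Set $Q_1=(U-N)Vn$ and $Q_2=Nn$, so that $Q_1/Q_2=V(1-p)/p$ exactly. Each additional key adds one cell over $[Q_1]$ and removes one cell over $[Q_2]$.

\subsection{Encoding a Leaf}
Consider a leaf $L$ whose $i$-th ID has $U_i$ elements and $j_i$ keys. Put $k=\sum j_i$ and $\Pi=\prod j_i!$. Let $k_\pm=\floor{(1\pm\eps_0)\mu}$, for a small constant $\eps_0$ chosen before $\kappa_0$. The leaf is typical if $k_-\le k\le k_+$ and the conclusion of Lemma~\ref{lem:hash}(b) holds. In that case
\[
 P(\mathbf j):=\prod_i\Bin_{U_i}(j_i)=2^{-O(\mu)}\ge n^{-O(1)}.
\]
Divide the leaf into $J$ classes called \emph{chunks}. If $J$ is a large enough constant power of two, a chunk has at most $\binom{g/J+2\mu}{g/J}\le n^{\eps/10}$ possible vectors of multiplicities, so we can index tables by them.

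The leaf owns $k-k_-$ cells over $[Q_1]$, $k_+-k$ cells over $[Q_2]$, a fixed number of words, and one cell with a fixed alphabet of size between $n^3$ and $n^5$. We choose the last two so that the product of all these alphabet sizes is
\begin{equation}\label{eq:cap}
 \mathrm{Cap}(k)=(1+\Theta(n^{-2}))\,V^kp^{-k}(1-p)^{k-U_L}A^{-2J}.
\end{equation}
Both sides grow by the factor $Q_1/Q_2$ when $k$ increases by one, so one choice works for all $k$. For small $\eps_0$, the number of words is $\Theta(\mu)$, and it can be the same for all leaves.

\paragraph{Step 1: Order the keys.}
Suppose the keys of ID $i$ are given in some order. We describe the key that has $t$ keys before it by an \emph{item} in $[(U_i-t)V]$. The item consists of the key's value and the rank of its quotient among those not used by the earlier keys.

Take the first $O(1)$ IDs with exactly one key, enough that their items combine into a number $z$ from a range of size at least $n^3\Pi$. Let $z\bmod\Pi$ select the orders within all the other IDs. These orders, together with $\floor{z/\Pi}$, determine $z$.

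\paragraph{Step 2: Change the base.}
We store the remaining items, listed by ID, in the leaf's cells and words, using the carries of~\cite{DPT}. The ratio of the product of their ranges to $\mathrm{Cap}(k)$ is polynomial in $n$, and it is at least $n^5$ because $A$ is large.

Divide the items into groups of a large constant size, with ranges $X_1,X_2,\dots$. Divide the cells greedily into groups with ranges $M_1,M_2,\dots$, so that $R_t:=\prod_{i\le t}X_i/M_i$ lies between $n^4$ and $n^5$ times the largest cell alphabet. When the cells run out, merge everything left into the last complete step. Every group has constant size. Since all item ranges agree up to a factor $1\pm n^{-\Omega(1)}$, the division can be tabulated in terms of $k$ and $U_L$.

Let $Y_0=1$, and let $Y_t$ be an integer within a factor $1\pm2n^{-4}$ of $(1+n^{-3})^tR_t$. Given $\mathbf j$, we compute it in constant time from tables of prefix products for each chunk. Put $D_t=\floor{M_t/Y_{t-1}}$, which is at least $n^4$ when the item groups are large enough. Step $t$ receives a carry in $[Y_{t-1}]$ and the group $x_t\in[X_t]$. It stores the carry and $x_t\bmod D_t$ in cell group $t$, and passes on the carry
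\[
 \floor{x_t/D_t}<(1+2n^{-4})X_tY_{t-1}/M_t\le Y_t .
\]
Group $t$ is recovered from cell groups $t$ and $t+1$, except that the last group needs the final carry.

\paragraph{Step 3: Store the multiplicities.}
The \emph{tail} is the pair formed by the final carry and $\floor{z/\Pi}$. By~\eqref{eq:cap}, its number of possible values is at most
\[
 (1+o(n^{-2}))\,V^k\prod_i\binom{U_i}{j_i}\Big/\mathrm{Cap}(k)\le A^{2J}P(\mathbf j).
\]
Write the tail in mixed radix, with one digit in $[\ceil{A^2P(\mathbf j')}]$ for each chunk $I$ with vector $\mathbf j'$. Given $k_I$, store this digit using a header whose outcome is $\mathbf j'$ and whose spill lies in $[\ceil{A\Bin_{U_I}(k_I)}]$. The values $P(\mathbf j')$ with total $k_I$ sum to $\Bin_{U_I}(k_I)$, so a header alphabet of size $(1+O(n^{-2}))A$ suffices.

\subsection{Query, Insertion, and Deletion}

\paragraph{Storage structure.}
The chunks of a bucket are the bottom nodes of a sum tree with labels $k_I$ and weights $\Bin_{U_I}$. A label is typical if its weight is at least $n^{-\kappa_1}$, for a large constant $\kappa_1$. By Lemma~\ref{lem:hash}, all leaves and labels are typical with high probability. The root's label and spill are the count and spill of Theorem~\ref{thm:net}. The leaves' words form the bucket's word array. The headers and each leaf's one remaining cell are stored separately, at fixed addresses.

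Cut the tree above the leaves into $O(1)$ layers of height at most $\lambda$. In each subtree of a layer, concatenate the stacks of each kind with a $B$-way adapter, $B\le2^\lambda$, from~\cite[Lemma~3.6]{LLYZ}. Given the $B$ lengths, this adapter has no redundancy, translates an address in constant time, and changes a length by one with $O(\log b)$ expected moves. Its tables have size $b^{O(B)}=n^{o(1)}$. The results are the bucket's two stacks, each of length $\Theta(b)$. All randomness used in this section is independent of that in Section~\ref{sec:net}.

\paragraph{Reading the multiplicities.}
In each header inside a bucket, reserve as many prefixes as fit in each set $\mathcal H_i$. These reservations depend on the node's own label. Use prefixes of about $(\eps/5)\log n$ bits for chunk headers, and of $O(\log\log n)$ bits for tree headers. Store the latter contiguously within each subtree of a layer.

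An outcome with conditional probability $q_i$ receives an unreserved $t$-bit prefix with probability $O(2^{-t}/q_i)$. By Lemma~\ref{lem:hash}(c), the multiplicities in the bucket of a fixed key, given its count, follow these conditional probabilities up to distance $n^{-\Omega(1)}$. Sum over outcomes and over the headers of the bucket. With long enough prefixes, all its headers have reserved prefixes with probability $1-O(b^{-10})$.

In that case, starting from $k_v$, one lookup per layer gives all the lengths that the adapters need, and $O(1)$ more lookups give $\mathbf j$. Otherwise we decode all of the bucket's headers by binary search, which adds $o(1)$ to the expected time.

\paragraph{Queries.}
To query $x$, read $k_v$ and $\mathbf j$, and decode the $j$ items of the ID of $x$. This takes $O(1+j^2)$ time and cell accesses, which is $O(1)$ in expectation by Lemma~\ref{lem:hash}(c).

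The tail is needed only if this ID was used for $z$ or has an item in the last group. Since the IDs are nearly independent and uniform, this has probability $O(1/\mu)$. We then decode the spills down from the bucket's root, in $O(\log b)=O(\mu)$ time. So a query takes $O(1)$ expected time.

\paragraph{Insertions and deletions.}
Decode the whole leaf and compute its new encoding. This takes $O(\mu+\sum_ij_i^2)$ time and accesses, which is $O(\log N)$ in expectation. Read the $O(\log b)$ cells that the bucket's adapters relocate. Then change $k_v$ in the network adapter, and write the relocated cells and the new leaf. Finally, re-encode the $O(\log b)$ headers on the path and write the bucket's spill. The total expected time is $O(\log N)$.

\paragraph{Redundancy analysis.}
A bucket with $J'$ chunks has $2J'-1$ headers, and pays another $\log A$ bits in Theorem~\ref{thm:net}. Up to $O(n^{-2})$ bits per header, these cancel the factors $A^{-2J}$ in~\eqref{eq:cap}. The total space is therefore
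\[
 \log\bigl(V^Np^{-N}(1-p)^{N-U}\bigr)+O(\log n)=\mathcal B(U,V,N)+\log\frac1{\Bin_U(N)}+O(\log n).
\]
Since $N$ is the mode of $\Bin_U$, we have $\Bin_U(N)\ge1/(U+1)$. So the redundancy is $O(\log n)$.

\subsection{Construction of the Whole Dictionary}\label{sec:whole}

\begin{lemma}\label{lem:core}
With the parameters of Section~\ref{sec:tools}, there is a strongly history-independent dictionary for at most $N$ keys that uses $\mathcal B(U,V,N)+O(\log n)$ bits, $O(\log N)$ expected update time and $O(1)$ expected query time. It reads $O(n^\eps)$ bits of tables and seeds.
\end{lemma}
\begin{proof}
We first pad the key set $S$ to exactly $N$ keys, without enlarging the universe. Write $[U]$ in rows of a large constant even width $a$, and rotate each column by an independent random offset. Each row contains $O(p)$ keys in expectation, so with high probability every row contains fewer than $a/2$ keys. We add this to the typicality conditions.

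By Hall's theorem, there is an injection that maps each subset of $[a]$ of size less than $a/2$ to a superset with one more element. Apply it to each of the first $N-|S|$ rows, give the added keys the value $0$, and store $|S|$. A query looks up one whole row and inverts the injection if needed. An update changes at most two rows. It becomes $O(1)$ alternating deletions and insertions.

Next, we handle atypical states by a \emph{fail mode}, marked by one bit. If the encoding of the current contents involves an atypical value, we store instead their rank among the at most $2\binom UNV^N$ possible contents. An update that meets an atypical value, even in an intermediate state, undoes its writes. It then decodes everything and encodes the new contents from scratch. Every operation in fail mode also works from scratch. This takes $O(N^{c_0})$ time for an absolute constant $c_0$, and happens with probability $N^{-C+O(1)}$. For large $C$, its expected cost is $o(1)$.

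We keep unused memory equal to zero. The mode and every part of the encoding are then functions of the contents and the seeds.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:hi}]
Suppose first that $R\le n/\log n$. Put $K=(n/R)^2\log^{c_3}n$, so that $\log K=O(\log(n/R))$. If $K>n/2$, use Lemma~\ref{lem:core} with $N=n$.

Otherwise, choose $d$ with $N_0:=n/2^d\in[K,2K)$, and permute the universe by Lemma~\ref{lem:hash}. Store each class at depth $d$ by Lemma~\ref{lem:core}, with universe size $U'=\ceil{U/2^d}$ and capacity $N=\ceil{N_0+\sqrt{N_0}\log n}$. These instances share their tables and seeds. By Lemma~\ref{lem:hash}(a), applied to any $n$-element superset of the keys, some instance overflows with probability at most $n^{-C+1}$. We handle this with a fail mode for the whole dictionary, as above. The space is at most
\[
 \log\binom{2^dU'}{2^dN}+2^dN\log V+O(2^d\log n)\le\mathcal B(U,V,n)+O\Bigl(\frac{n\log^2n}{\sqrt K}\Bigr)\le\mathcal B(U,V,n)+R .
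\]
In both cases, updates take $O(\log K)$ expected time and queries take $O(1)$ expected time.

For $R>n/\log n$, Theorem~\ref{thm:main} is~\cite[Theorem~1.1]{LLYZ}, and Theorem~\ref{thm:hi} follows from the case $R=n/\log n$. Finally, if $R\ge n^{\Omega(1)}$, apply the result with redundancy $R/2$ and an $\eps$ so small that the tables and seeds fit in the other half.
\end{proof}

\appendix

\section{Hash Permutation Families}\label{app:hash}
\begin{proof}[Proof of Lemma~\ref{lem:hash}]
Choose $O(1)$ depths $0=d_0<d_1<\cdots$ with $2^{d_{i+1}-d_i}\le n^{\gamma/4}$, the last three being those of the buckets, leaves and IDs. In round $i$, view each class at depth $d_i$ as a grid whose columns are its subclasses at depth $d_{i+1}$. Only the last row can be incomplete. First rotate each column by a hash of its name. Then rotate each complete row by a hash of its name. These are Feistel-type steps, as in~\cite{LLYZ}.

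Suppose the class has at most $\max(2N/2^{d_i},2b)$ keys. After the column rotations, the expected number of keys in a row is at most $n^{-\gamma/2}$, however the keys were spread among the columns. So a row has $a$ or more keys with probability at most $n^{-\gamma a/2}$. For a large constant $a$, all rows have fewer than $a$ keys, except with probability $n^{-C}$.

(a) Consider a subclass at depth $d\in(d_i,d_{i+1}]$ of a class with $k$ keys. After the row rotations, its count is a sum of highly independent variables in $[0,a]$, with mean $k2^{d_i-d}\pm a$. The Chernoff bound controls the deviation added in this round. A deviation of $z\sqrt{\mu_{I'}}$ at an ancestor $I'$ contributes $z\sqrt{\mu_{I'}}\,\mu_I/\mu_{I'}\le z\sqrt{\mu_I}$ at $I$. Adding the $O(1)$ rounds proves (a), and inductively justifies the assumed bound on the number of keys.

(b) With high probability, a leaf has $k\in[0.9\mu,2\mu]$ keys. The rotations of its nonempty rows in the last round are fully independent. Take $g\ge200a^2\mu$, and reveal the rows one at a time, starting with the incomplete row. Each row hits an occupied ID with probability at most $ak/g\le1/(100a)$. Except with probability $e^{-\Omega(k/a)}$, at most $k/(10a)$ rows do so. Then at least $0.8k$ keys are alone in their IDs.

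For the product, split the keys of complete rows into $a$ groups, each with at most one key per row. The IDs within a group are independent and uniform. A group of $k'$ keys has multiplicities $\mathbf j$ with probability $k'!/(g^{k'}\prod j_i!)\le1/\prod j_i!$, and there are at most $2^{g+k}$ vectors $\mathbf j$. So $\prod j_i!\le2^{g+2k}$, except with probability $2^{-k}$. Merging the groups and the incomplete row multiplies the product of these bounds by at most $(a+1)^k$. The failure probabilities are small enough when $\kappa_0$ is large.

(c) In each round, $x$ lies in an incomplete row with probability $n^{-\Omega(1)}$. Define the round's digit of $v^*$ to be a fresh uniform digit in that case, and the new column of $x$ otherwise. Each digit is uniform given everything that precedes its round's row rotations. So conditioning on $v^*$ fixes at most one row rotation per round. This changes a mean by at most $a$, and the proof of (a) is unaffected.

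Finally, consider the last two rounds within the bucket of $x$. Except with probability $n^{-\Omega(1)}$, the at most $2b+1$ relevant keys lie in distinct complete rows. Their new columns are then independent and uniform.
\end{proof}

\section{Proofs of the Binomial Estimates}\label{app:bin}
\begin{proof}[Proof of Lemma~\ref{lem:bin}]
At $z$ standard deviations from the mean, Stirling's formula gives the Gaussian density with relative error $O((1+|z|^3)/\sqrt{py}+p(1+z^2))$. This proves (a).

The numbers $\Bin_y(j)$ are the coefficients of $(1-p+pX)^y$, except for omitted terms whose absolute values sum to $n^{-\omega(1)}$. Up to that error, the Fourier transform of $\Bin_y$ is
\[
 F_y(\theta)=(1-p+pe^{\mathrm i\theta})^y,\qquad\text{and}\qquad |F_y(\theta)|\le e^{-\Omega(py\theta^2)}\quad\text{for }|\theta|\le\pi .
\]
Expand the indicator of $j\equiv r$ in the characters of $\mathbb Z_s$. The trivial character contributes $\Bin_{y+y'}(k)/s$. Up to a phase, the $t$-th character contributes $1/s$ times a Fourier coefficient of $F_y(\theta+2\pi t/s)F_{y'}(\theta)$. For $t\ne0$, one of the two arguments is at distance at least $\pi/s$ from $2\pi\mathbb Z$. The product is therefore at most $e^{-\Omega(\sigma^2/s^2)}=n^{-\omega(1)}$ for every $\theta$. This proves (b).
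\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:num}]
Let $L=\ceil{4\Sigma\log n}$. On its cube, each $f_i$ agrees up to $n^{-\omega(1)}$ with its periodization modulo $L$, which is
\[
 L^{-d}\sum_{j\in\mathbb Z_L^d}\widehat f_i(2\pi j/L)\,e^{-2\pi\mathrm i\langle j,x\rangle/L}.
\]
The frequencies with $\|j\|_\infty>\log^2n$ contribute $n^{-\omega(1)}$, which leaves $O(\log^6n)$ terms. This evaluates $f_1$.

For the sum, restrict $Y$ to the sub-box on which both arguments lie in their cubes, and multiply the two expansions. Each of the $O(\log^{12}n)$ resulting terms sums over the box to a product of $d$ geometric series. Their ratios are $L$-th roots of unity, so they can be evaluated in closed form with $O(\log n)$ bits of precision.
\end{proof}

\end{document}
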